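\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tp}{\mathsf T}
\newcommand{\n}[1]{\lVert#1\rVert}
\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Gradient descent with loss of derivatives]{Gradient descent with loss of derivatives:\\ a Nash--Moser theorem and its sharp threshold}
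\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a local criterion for gradient flows and gradient descent to reach a global minimiser of a nonlinear least-squares functional when the linearised problem loses derivatives, so that no Kurdyka--{\L}ojasiewicz inequality is available. Suppose that the linearisation gains $b$ derivatives and that its inverse loses $a$ derivatives. If $a<2b$ and the data are small and smooth, then gradient descent with constant step-size converges in the smooth topology to an exact solution, faster than any power of time. For every $a\ge2b$ we construct a counterexample. As a consequence, Nash--Moser problems can be solved by steepest descent in a Sobolev norm of high order, without smoothing operators and without inverting the linearisation. Applications include Nash's perturbation theorem for isometric embeddings, deep residual networks trained on the population loss, and Wasserstein gradient flows of kernel discrepancies.
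\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a nonlinear map between Hilbert spaces $X_0$ and $Y_0$, let $y\in Y_0$, and put
\[
r(u):=F(u)-y,\qquad f(u):=\tfrac12\n{r(u)}_0^2 .
\]
The simplest ways to look for a solution of $F(u)=y$ are the \emph{gradient flow}
\begin{equation}\label{flow}
\dot u_t=-\nabla f(u_t),\qquad u_0=x_0,
\end{equation}
and \emph{gradient descent} with step-size $\tau>0$,
\begin{equation}\label{gd}
x_{k+1}=x_k-\tau\nabla f(x_k).
\end{equation}
We ask which information near the starting point guarantees that they converge to a zero of $f$. Throughout we write
\[
A(u):=DF(u),\qquad K(u):=A(u)A(u)^*,
\]
so that $\nabla f=A^*r$, and $\dot r=-Kr$ along \eqref{flow}.

\subsection*{The {\L}ojasiewicz conditions}
If $K$ is bounded below by a positive constant on a ball around $x_0$, then $f$ satisfies the Polyak--{\L}ojasiewicz inequality \cite{Pol} there. If in addition $f(x_0)$ is small, the trajectory stays in the ball and converges to a solution \cite{OS,Cha}. Dello Schiavo, Maas and Pedrotti \cite{DMP} extended this criterion to lower semicontinuous functionals on complete metric spaces. They assume the Kurdyka--{\L}ojasiewicz inequality \cite{Kur}
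\begin{equation}\label{KL}
\theta'(f)\,|\nabla f|\ge1\qquad\text{on }B_R(x_0)\cap\{0<f\le f(x_0)\},
\end{equation}
where $\theta$ is continuous and increasing, $\theta(0)=0$, and $R\ge\theta(f(x_0))$.

When the datum $y$ is a function, $K$ is often compact. This happens for networks trained on a continuous data distribution, for Wasserstein flows of kernel discrepancies, and for ill-posed inverse problems. In that case \eqref{KL} can fail near the solution for every $\theta$, even if $F$ is linear (Remark~\ref{noKL}).

\subsection*{Loss of derivatives}
In many such problems the linearised equation can still be solved, but the solution is less regular than the datum. Since Nash \cite{Nas} and Moser \cite{Mos}, equations of this kind have been treated by schemes designed for the purpose. These combine an inverse of $A(u)$ with a schedule of smoothing operators or Galerkin projections; see \cite{Ham,AG,ES}. The iteration \eqref{gd} has neither ingredient. We show that it nevertheless succeeds, and we determine how much loss it tolerates.

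\subsection{Main results}
Let $(X_s)_{s\ge0}$ and $(Y_s)_{s\ge0}$ be Hilbert scales, such as Sobolev spaces on a closed manifold, with norms $\n\cdot_s$ and intersections $X_\infty$, $Y_\infty$ (see \S\ref{sec:scales}). Gradients and adjoints refer to $X_0$ and $Y_0$.

\begin{definition}[Condition $(T_{a,b})$]\label{def:T}
Let $a\ge b>0$. We say that $F$ satisfies \emph{Condition $(T_{a,b})$} if there are $d\ge2b$, $\rho\in(0,1]$ and $L\ge1$ such that the following holds on $U:=\{u\in X_\infty:\n u_d<\rho\}$. The maps $F\colon U\to Y_\infty$ and $A^*\colon U\times Y_\infty\to X_\infty$ are smooth, $F(0)=0$, $\n{A(u)}_{X_0\to Y_0}\le L$, and $K(u)$ is a bijection of $Y_\infty$. Moreover, for every $s\ge d$, with constants depending on $s$,
\begin{align}
\n{F(u)}_s&\lesssim\n u_{s-b},\qquad \n{A(u)^*h}_s\lesssim\n h_{s-b}+\n u_s\n h_d,\tag{T1}\label{T1}\\
\n{K(u)^{-1}h}_s&\lesssim\n h_{s+2a}+\n u_{s+d}\n h_d,\tag{T2}\label{T2}\\
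\n{\mathcal B(u)[v,h]}_s&\lesssim\n v_{s+d}\n h_d+\n v_d\n h_{s+d}+\n u_{s+d}\n v_d\n h_d,\tag{T3}\label{T3}
\end{align}
where $\mathcal B(u)[v,h]$ stands for either $D^2F(u)[v,h]$ or $DK(u)[v]h$.
\end{definition}

Thus $A$ gains $b$ derivatives, and its inverse loses $a$. The loss $d$ in the nonlinear terms is arbitrary. The map $A$ need not be injective, and no solution is assumed to exist.

\begin{theorem}[Convergence of gradient flows]\label{thm:flow}
Suppose that $F$ satisfies Condition $(T_{a,b})$ with $a<2b$. For every sufficiently large integer $N$, and $S:=2a(N+2)+3d$, there are $\delta,C>0$ with the following property. If $x_0\in X_\infty$ and $y\in Y_\infty$ satisfy
\[
\n{x_0}_S+\n y_S\le\eps\quad\text{for some }\eps\in(0,\delta],
\]
then \eqref{flow} has a solution in $C^1([0,\infty);U)$, and every such solution satisfies:
\begin{enumerate}[$(i)$]
\item \emph{(confinement)} $\n{u_t}_d\le C\eps$ for all $t\ge0$;
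\item \emph{(convergence)} $u_\infty:=\lim_{t\to\infty}u_t$ exists in $X_\infty$, belongs to $U$, and $F(u_\infty)=y$;
\item \emph{(convergence rates)} $\n{F(u_t)-y}_0\le C\eps(1+t)^{-N}$ for all $t\ge0$. Moreover, for all $s,n\ge0$,
\[
\n{u_t-u_\infty}_s+\n{F(u_t)-y}_s=O(t^{-n})\qquad\text{as }t\to\infty .
\]
\end{enumerate}
\end{theorem}

Smallness in one fixed norm therefore gives all polynomial rates in all norms. For $x_0=0$ the smallness follows, by interpolation, from a small initial loss and a bound on $\n y_{S+1}$. The restriction $a<2b$ cannot be relaxed, even to include equality.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $a\ge2b>0$. There are a Hilbert scale, a polynomial bijection $F\colon X_\infty\to X_\infty$ with polynomial inverse satisfying Condition $(T_{a,b})$, and a vector $e\in X_\infty$, such that for $y=0$ and every $\eps\ne0$ the maximal solution of \eqref{flow} starting at $\eps e$ is unbounded in $X_d$.
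\end{theorem}

Taking the gradient in a stronger norm adds the same amount to $a$ and $b$. Hence the threshold can always be met in the setting of the Nash--Moser inverse function theorem, provided the adjoints are tame as well.

\begin{corollary}[Sobolev gradients]\label{cor:sob}
Let $(E_s)$ and $(Y_s)$ be Hilbert scales, and let $F$ be a smooth tame map from a neighbourhood of $0$ in $E_\infty$ to $Y_\infty$ with $F(0)=0$. Suppose that $DF(u)$ and its adjoint $DF(u)^\tp$ with respect to $E_0$ and $Y_0$ are bijections between $E_\infty$ and $Y_\infty$, and that the families $DF^\tp$, $DF^{-1}$ and $(DF^\tp)^{-1}$ are smooth tame. Then, for all large $m$, the map $F$ satisfies Condition $(T_{a,b})$ with $a<2b$ in the scale $X_s:=E_{s+m}$.
\end{corollary}

In \S\ref{sec:appl} we also verify the condition for three underdetermined problems: isometric embeddings, residual networks of any depth, and kernel discrepancies.

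The closest earlier results are those of Chizat, Colombo, Colombo and Fern\'andez-Real \cite{CCCF1,CCCF2}. They prove local convergence at polynomial rates for Wasserstein and Stein flows with kernels of Riesz type, and for shallow networks. They interpolate between the dissipation and a high norm, which they keep bounded by energy and commutator estimates specific to the equation. They need much less regularity than we do, and their smallness threshold depends on the rate. Welper \cite{Wel} uses interpolation to control the training error of deep networks down to a level set by the width. For inverse problems, \eqref{gd} is the Landweber iteration. Its convergence theory assumes that a solution exists, together with a tangential cone condition, a H\"older stability estimate or a variant of these \cite{HNS,HQS,Kin}. Neuberger's theory of Sobolev gradients \cite{Neu} relies on gradient inequalities like \eqref{KL}.

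We let the high norms grow. Playing such growth against decay is Nash's idea, and it was used for dissipative equations by Toscani and Villani \cite{TV}. The new ingredient is the quantity
\[
w_t=\big(K(u_t)^{-1}+t/J\big)^J\,r(u_t),\qquad J=N+1,
\]
whose norm would be non-increasing if $K$ were constant. By \eqref{T1}, only frequencies up to about $t^{1/2b}$ are active at time $t$. If $r$ decays like $t^{-N}$, the variation of $K$ therefore forces $w_t$ by about $t^{aN/b-2N}$, which is integrable for large $N$ when $a<2b$. A threshold $2$ with the same quadratic origin appears in the inverse function theorem of {\L}ojasiewicz and Zehnder \cite{LZ}. There it limits the solvability of the equation, whereas in Theorem~\ref{thm:sharp} only the algorithm fails.

\subsubsection*{Discrete schemes}
Gradient descent needs no further assumption, and the admissible step-size is the usual one for the linearised problem.

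\begin{theorem}[Convergence of gradient descent]\label{thm:gd}
Under the assumptions of Theorem~\ref{thm:flow}, let $0<\tau\le L^{-2}$. Then the iterates \eqref{gd} remain in $U$, and $(i)$--$(iii)$ hold with $x_k$ in place of $u_t$ and $t=k\tau$. The constants, including $\delta$, do not depend on $\tau$.
\end{theorem}

If an equilibrium is given, it suffices to invert the linearisation at that point. This yields a principle of linearised stability without a spectral gap.

\begin{theorem}[Stability of equilibria]\label{thm:eq}
Let $b\le a<2b$, let $U$ be as above, and let $G\colon U\to X_\infty$ be smooth with $G(0)=0$. Suppose that $K_0:=DG(0)$ is a bijection of $X_\infty$ and is self-adjoint on $X_0$ with $0\le K_0\le L^2$. Suppose also that $D^2G$ satisfies \eqref{T3} and that, for $s\ge d$,
\[
\n{G(u)}_s\lesssim\n u_{s-2b}+\n u_s\n u_d,\qquad \n{K_0^{-1}v}_s\lesssim\n v_{s+2a}.
\]
Then Theorems~\ref{thm:flow} and~\ref{thm:gd} hold with $\nabla f$ replaced by $G$, $F$ by the identity, and $y=0$.
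\end{theorem}

Take $G=A^*F$, with $F$ and $A^*$ smooth tame and satisfying \eqref{T1}, and with the true solution placed at the origin. If $A(0)^*A(0)$ has an inverse losing $2a<4b$ derivatives, we obtain local convergence of the Landweber iteration for exact data, with no tangential cone condition.

\subsection*{Plan of the work}
We fix notation in \S\ref{sec:scales} and prove Theorem~\ref{thm:flow} in \S\ref{sec:flow}. Section~\ref{sec:comments} discusses Condition $(T_{a,b})$ and contains the proofs of Corollary~\ref{cor:sob} and Theorem~\ref{thm:sharp}. The applications are in \S\ref{sec:appl}. Theorems~\ref{thm:gd} and~\ref{thm:eq} are proved in \S\ref{sec:discrete}. The appendix contains two auxiliary lemmas used in the applications.

\section{Tame maps on Hilbert scales}\label{sec:scales}

A \emph{Hilbert scale} consists of a real Hilbert space $X_0$ and a self-adjoint operator $\Lambda\ge1$ with compact inverse. We set $X_s:=\operatorname{dom}\Lambda^s$ and $\n v_s:=\n{\Lambda^sv}_0$. The norms increase with $s$ and satisfy
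\[
\n v_{(1-\vartheta)s+\vartheta s'}\le\n v_s^{1-\vartheta}\n v_{s'}^{\vartheta},\qquad0\le\vartheta\le1 .
\]
Smoothness of maps between the Fr\'echet spaces $X_\infty$ and $Y_\infty$ is understood as in \cite{Ham}: the iterated directional derivatives exist and are jointly continuous. A map $\Phi$ is \emph{tame} if locally $\n{\Phi(u)}_s\lesssim1+\n u_{s+p}$ for a fixed $p$ and all large $s$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. Such maps are closed under composition. By homogeneity in $v$ and $h$, the estimate \eqref{T3} holds for some $d$ and $\rho$ whenever $F$ and $A^*$ are smooth tame \cite[\S II.2.1]{Ham}. Condition $(T_{a,b})$ is preserved when $d$ is increased or $\rho$ is decreased.

We say that a family of linear operators $T(u)$ has \emph{order} $p$ if, for some $d$ and all $s\ge d$,
\[
\n{T(u)h}_s\lesssim\n h_{s+p}+\n u_{s+d}\n h_d\qquad\text{whenever $\n u_d$ is small.}
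\]
Substituting one such estimate into another and increasing $d$ shows that orders add under composition. Estimate \eqref{T2} says that $K^{-1}$ has order $2a$.

Now assume Condition $(T_{a,b})$. From \eqref{T1} we get, for $u\in U$,
\begin{align}
\n{r(u)}_s&\lesssim\n u_s+\n y_s&&(s\ge d),\label{e1}\\
\n{\nabla f(u)}_s&\lesssim\n{r(u)}_s+\n u_s\n{r(u)}_d&&(s\ge d),\label{e2}\\
\n{\nabla f(u)}_s&\lesssim\n u_{s-2b}+\n y_s+\n u_s\n{r(u)}_d&&(s\ge d+b).\label{e3}
\end{align}
The operator $K(u)$ is self-adjoint on $Y_0$ with $0\le K(u)\le L^2$. Its range is dense, so it is injective, and the spectral theorem applies to $K(u)^{-1}$. The identity
\[
K(u')^{-1}-K(u)^{-1}=-K(u')^{-1}\big(K(u')-K(u)\big)K(u)^{-1}
\]
and \eqref{T2} show that $K^{-1}$ is $C^1$ on $U\times Y_\infty$, with derivative $-K^{-1}DK[v]K^{-1}$.

\section{Convergence of gradient flows}\label{sec:flow}

In this section $F$ satisfies Condition $(T_{a,b})$ with $a<2b$, and $\n y_d\le1$. Most of the argument applies to gradient descent as well, so we set it up for both.

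\begin{definition}[Descent curve]
For $0<\tau\le L^{-2}$ put $[t]:=\tau\lfloor t/\tau\rfloor$, and for $\tau=0$ put $[t]:=t$. A \emph{$\tau$-curve} is a continuous, piecewise $C^1$ map $u\colon[0,T]\to U$ with $u_0=x_0$ and $\dot u_t=-\nabla f(u_{[t]})$. We write $r_t:=r(u_t)$.
\end{definition}

A $0$-curve solves \eqref{flow}, and for $\tau>0$ a $\tau$-curve is the affine interpolation of \eqref{gd}. Put $\br t:=1+t$, so that $\br{[t]}\le\br t\le2\br{[t]}$. By \eqref{e1} the quantity $\n r_d$ is bounded on $U$. Hence \eqref{e3} and Gronwall's lemma give
\begin{equation}\label{crude}
\n{u_t}_s\le C_{s,T_0}\big(\n{x_0}_s+\n y_s\big)\qquad\text{for }t\le T_0,\ s\ge d+b,
\end{equation}
uniformly in $\tau$.

\begin{lemma}[Existence]\label{lem:ex}
For $x_0\in U$, equation \eqref{flow} has a local solution. A solution on a bounded interval $[0,T)$ with $\sup_t\n{u_t}_d<\rho$ extends beyond $T$.
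\end{lemma}

\begin{proof}
By \eqref{crude} and \eqref{e3}, the $\tau$-curves are Lipschitz in every $X_s$ on bounded intervals, uniformly in $\tau$. In particular they stay in a closed ball inside $U$ for a time independent of $\tau>0$. The embeddings of the scale are compact, so by the Arzel\`a--Ascoli theorem a subsequence converges as $\tau\to0$, uniformly in every $X_s$. The limit solves \eqref{flow}. The same Lipschitz bounds show that a solution as in the second claim has a limit in $U$ as $t\uparrow T$, from which it can be restarted.
\end{proof}

Since $a<2b$, we can fix $\gamma$ with
\[
\frac1{2b}<\gamma<\frac1a .
\]
Then $1<2b\gamma\le2a\gamma<2$, so there is $N_0$ such that all $N\ge N_0$ satisfy
\begin{equation}\label{N0}
N\ge2\gamma d+2,\qquad2N\ge\gamma\big(2a(N+2)+3d\big)+2,\qquad(2a\gamma-1)(2b\gamma-1)N>2 .
\end{equation}
We call $(N,S)$ \emph{admissible} if $N\ge N_0$ is an integer and $S\ge2a(N+2)+3d$. For such a pair, $p:=\gamma S-N$ satisfies $p(2b\gamma-1)>2$, and in particular $p>2$.

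In the next three lemmas $(N,S)$ is admissible, and $u$ is a $\tau$-curve such that
\begin{equation}\label{B}
\n{r_t}_0\le M\br t^{-N}\quad\text{and}\quad\n{u_t}_S\le M\br t^{p}\qquad\text{for all }t\in[0,T],
\end{equation}
where $M\ge\eps\ge\n{x_0}_S+\n y_S$. Implicit constants may depend on $F$, $N$, $S$ and an upper bound for $M$, but not on $\tau$ or $T$. At time $t$ we write
\[
\omega:=\br t^\gamma,\qquad\alpha:=M\br t^{-N},
\]
and we use the notation $h\prec_\sigma\beta$ to mean that $\n h_s\lesssim\beta\omega^s$ for all $s\in[d,\sigma]$.

\begin{lemma}[Growth bounds]\label{lem:growth}
There is $\vartheta>0$, depending only on $b$, $\gamma$ and $p$, such that for $t\in[0,T]$:
\begin{enumerate}[$(a)$]
\item $r_t\prec_S\alpha$ and $\nabla f(u_t)\prec_S\alpha$;
\item $\n{u_t}_s\lesssim M\omega^{(s-k)_+}$ for $0\le s\le S$, where $k:=(N-2)/\gamma\ge2d$;
\item $\n{u_t}_S\lesssim M\br t^{p-\vartheta}$.
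\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$: By \eqref{e1} and \eqref{B} we have $\n{r_t}_0\le\alpha$ and $\n{r_t}_S\lesssim\alpha\omega^S$. Interpolation gives $r_t\prec_S\alpha$. Since $N\ge\gamma d$, we have $\n{u_t}_S\lesssim\omega^{S-d}$. Interpolating with $\n{u_t}_d\le1$ gives $\n{u_t}_s\lesssim\omega^{s-d}$ for $d\le s\le S$. Now \eqref{e2} yields the bound on $\nabla f$.

$(b)$: For $k\le s\le S$, part $(a)$ gives $\n{\dot u_t}_s\lesssim M\br t^{-2}\omega^{s-k}$. Integrate in time. For $s<k$ use the monotonicity of the norms.

$(c)$: Put $\vartheta:=2b\gamma p/(p+2)-1$, which lies in $(0,1)$. Since $\gamma(S-k)=p+2>2b\gamma$, we can interpolate between $\n{u_t}_k\lesssim M$ and \eqref{B} to obtain
\[
\n{u_t}_{S-2b}\lesssim M\br t^{p(1-2b/(S-k))}=M\br t^{p-1-\vartheta}.
\]
Moreover $\n{u_t}_S\n{r_t}_d\lesssim M\br t^{p-2}$ by $(a)$ and \eqref{N0}, and $\n y_S\le M$. As $p>2$, estimate \eqref{e3} gives $\n{\dot u_t}_S\lesssim M\br t^{p-1-\vartheta}$, and we integrate.
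\end{proof}

Set $J:=N+1$ and
\[
H_t(u):=K(u)^{-1}+t/J,\qquad w_t:=H_t(u_t)^Jr_t .
\]

\begin{lemma}[Quadratic terms]\label{lem:quad}
We have $\n{w_0}_0\lesssim\eps$. Furthermore, let $t\in[0,T]$, let $u'$ and $u''$ be points of the curve at times in $[t-1,t]$, and let $v,h\prec_S\alpha$. Then
\[
\n{D(H_t^J)(u')[v]h}_0+\n{H_t(u')^JD^2F(u'')[v,v]}_0\lesssim M^2\br t^{-2}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:growth}$(b)$, both points satisfy $\n u_{s+d}\lesssim\omega^{s-d}$ for $d\le s\le S-d$. Also $t\le\omega^{2a}$. Hence \eqref{T2} and \eqref{T3} give two rules, valid at both points for $\sigma\le S-d$:
\begin{align*}
g\prec_\sigma\beta\quad&\Longrightarrow\quad K^{-1}g\prec_{\sigma-2a}\beta\omega^{2a}\ \text{ and }\ H_tg\prec_{\sigma-2a}\beta\omega^{2a},\\
g\prec_\sigma\beta\quad&\Longrightarrow\quad\mathcal B[v,g]\prec_{\sigma-d}\alpha\beta\omega^{2d}.
\end{align*}
At $t=0$ we have $\omega=1$ and $r_0\prec_{S-d}\eps$. Applying the first rule $J$ times gives $\n{w_0}_0\lesssim\eps$. Next,
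\[
D(H_t^J)[v]h=-\sum_{i=0}^{J-1}H_t^iK^{-1}DK[v]K^{-1}H_t^{J-1-i}h .
\]
Each summand, and also $H_t^JD^2F[v,v]$, is estimated by starting from $\sigma=S-d$ and applying the second rule once and the first rule at most $N+2$ times. The final index is at least $S-2d-2a(N+2)\ge d$. So the $\n\cdot_d$-norm of each of these terms is at most a constant times
\[
\alpha^2\omega^{2a(N+2)+3d}\le M^2\br t^{-2},
\]
where we used \eqref{N0}.
\end{proof}

\begin{lemma}[Energy bound]\label{lem:decay}
If $\tau=0$, then $\n{r_t}_0\lesssim(\eps+M^2)\br t^{-N-1}$ for $t\in[0,T]$.
\end{lemma}

\begin{proof}
Since $\dot r_t=-Kr_t$ and $K$ commutes with $H_t$,
\[
\dot w_t=(H_t^{-1}-K)w_t+D(H_t^J)(u_t)[\dot u_t]r_t .
\]
By the spectral theorem $H_t^{-1}\le K$, so the first term does not increase $\n{w_t}_0$. By Lemmas~\ref{lem:growth}$(a)$ and~\ref{lem:quad}, the second has norm $\lesssim M^2\br t^{-2}$. Hence $\n{w_t}_0\lesssim\eps+M^2$. Finally $H_t\ge L^{-2}+t/J\gtrsim\br t$, so $\n{r_t}_0\lesssim\br t^{-J}\n{w_t}_0$.
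\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $N\ge N_0$ and $S=2a(N+2)+3d$. Suppose that \eqref{B} holds on $[0,T]$ with $\eps\le M\le1$. By Lemmas~\ref{lem:growth} and~\ref{lem:decay} there is $C_1\ge1$, independent of $M$, $\eps$ and $T$, such that
\[
\n{r_t}_0\le C_1(\eps+M^2)\br t^{-N},\qquad\n{u_t}_S\le C_1M\br t^{p-\vartheta},\qquad\n{u_t}_d\le C_1M .
\]
Choose $T_0$ with $C_1\br{T_0}^{-\vartheta}\le\frac12$. By \eqref{crude} and \eqref{e1} there is $C_2$ such that $\n{u_t}_S\le C_2\eps$ for $t\le T_0$, and $\n{r_0}_0\le C_2\eps$. Now take $M:=4(C_1+C_2)\eps$, and choose $\delta$ so small that $C_1M\le\rho/4$.

With these choices \eqref{B} holds strictly at $t=0$. Whenever it holds on $[0,T]$, it holds there with $M/2$ in place of $M$. By continuity it holds as long as the curve is defined, and so does $\n{u_t}_d\le C_1M\le\rho/4$. Lemma~\ref{lem:ex} then gives global existence. This proves $(i)$ and the first bound in $(iii)$.

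For the remaining claims we show the following: if \eqref{B} holds on $[0,\infty)$ for an admissible pair $(N,S)$ and some $M$, then it holds for an admissible pair $(N+1,S')$ and some $M'$. No smallness is needed here, and constants may depend on all norms of $x_0$ and $y$.

Lemma~\ref{lem:decay} already gives $\n{r_t}_0\lesssim\br t^{-N-1}$. By Lemma~\ref{lem:growth}$(a)$, the function $t\mapsto\n{r_t}_d$ is integrable. Therefore \eqref{e3} and Gronwall's lemma show that, for $s\ge d$ and $q\ge0$,
\[
\n{u_t}_s\lesssim\br t^q\quad\Longrightarrow\quad\n{u_t}_{s+2b}\lesssim\br t^{q+1}.
\]
Thus $\n{u_t}_{S+2bj}\lesssim\br t^{p+j}$ for all integers $j\ge0$. Take $j$ so large that $j(2b\gamma-1)\ge1$ and that $(N+1,S')$ is admissible, where $S':=S+2bj$. Then $p+j\le\gamma S'-(N+1)$, as required.

By induction, \eqref{B} holds for arbitrarily large $N$. By Lemma~\ref{lem:growth}$(a)$, both $\n{r_t}_s$ and $\n{\dot u_t}_s$ then decay faster than any power of $t$, for every $s$. This proves $(ii)$ and the rest of $(iii)$.
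\end{proof}

\section{Comments on the assumption}\label{sec:comments}

\begin{remark}[Comparison with \cite{DMP}]\label{noKL}
The linear map $F=\Lambda^{-a}$ on an infinite-dimensional scale satisfies Condition $(T_{a,a})$. Let $y=0$, and let $e_i$ be unit eigenvectors of $\Lambda$ with eigenvalues $\lambda_i\to\infty$. At $u=\beta e_i$ we have $|\nabla f|=2f/\beta$. Suppose that \eqref{KL} held near the minimiser. Then for a small fixed $\beta_0$ and $z_i:=f(\beta_0e_i)\to0$, we would have $\theta'(z)\ge\beta_0/4z$ on $[z_i/4,z_i]$ for large $i$. This contradicts the continuity of $\theta$ at $0$.
\end{remark}

\begin{remark}[Optimality of the rate]
For the same map take $x_0=0$ and $y=\eps\lambda_i^{-S}e_i$. At time $t=\lambda_i^{2a}$ the residual has norm $\eps e^{-1}t^{-S/2a}$. So a bound of order $\eps t^{-N}$ requires $S\ge2aN$, and the index $S$ in Theorem~\ref{thm:flow} is optimal up to an additive constant.
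\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:sob}]
By tameness and homogeneity, there is $p$ such that each family $T$ among $DF$, $DF^\tp$, $DF^{-1}$, $(DF^\tp)^{-1}$ satisfies $\n{T(u)h}_s\lesssim\n h_{s+p}+\n u_{s+p}\n h_{2p}$ in the original scales, for $s\ge p$ and $\n u_{2p}$ small. Integrating along a segment gives $\n{F(u)}_s\lesssim\n u_{E_{s+p}}$. In the scale $X_s=E_{s+m}$ we have
\[
A^*=\Lambda^{-2m}DF^\tp,\qquad K^{-1}=(DF^\tp)^{-1}\Lambda^{2m}DF^{-1}.
\]
If $m\ge2p$, then $A$ is bounded from $X_0$ to $Y_0$. For large $d$, \eqref{T1} holds with $b=m-p$, \eqref{T2} holds with $a=m+p$, and \eqref{T3} follows from tameness. Finally $a<2b$ as soon as $m>3p$.
\end{proof}

\begin{example}[Small divisors]
Let $\xi\in\R^n$ be Diophantine, let $u\colon\T^n\to\R^n$ have mean zero, and put $\varphi:=\id+u$. The normal form problem for vector fields close to $\xi$ is the equation $F(u,c)=y$ with $F(u,c):=c+(\partial_\xi u)\circ\varphi^{-1}$, $c\in\R^n$. Here
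\[
DF(u,c)(v,c')=c'+\big(D\varphi\,\partial_\xi((D\varphi)^{-1}v)\big)\circ\varphi^{-1}.
\]
The inverse is built from multiplications, compositions, averages and the Fourier multiplier $\partial_\xi^{-1}$, and so are the adjoints. Hence Corollary~\ref{cor:sob} applies: gradient descent in $H^m$, with $m$ large, finds the conjugacy.
\end{example}

The counterexample is a cascade. In each of a sequence of finite-dimensional blocks, the linear dynamics carries a signal from frequency $\nu$ to frequency $\nu^{a/b}$. The square of that signal drives the next block.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{The map.} Let $\lambda:=a/b\ge2$, and fix $\nu_0\ge3$ with $\nu_0^{2a(\lambda-1)}\ge2$. For $j\ge0$ set
\[
\nu_j:=\nu_0^{\lambda^j},\qquad\kappa_j:=\nu_j^{-a}=\nu_{j+1}^{-b},\qquad\ell_j:=\lceil\log\nu_{j+1}\rceil .
\]
Note that $\kappa_j^2\ge2\kappa_{j+1}^2$. Let $X_0=Y_0$ be the Hilbert sum of the spaces $\R^{\ell_j+1}$. In block $j$ denote the standard basis by $e_0,\dots,e_{\ell_j}$, and let $\Lambda e_i:=\nu_j(\nu_{j+1}/\nu_j)^{i/\ell_j}e_i$. Let $W_j$ be the adjacency matrix of the path $0,1,\dots,\ell_j$, and put $V_j:=\exp(-W_j)$. Consecutive eigenvalues of $\Lambda$ in a block have ratio at most $3$. Hence $W_j$, and with it $V_j^{\pm1/2}$, is bounded in every norm $\n\cdot_s$ uniformly in $j$. The symmetric operator $\mathcal A:=\bigoplus_j\kappa_jV_j^{1/2}$ therefore has order $-b$, and its inverse has order $a$.

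Write $u=(u_j)_j$ and $p_j:=\br{u_j,e_{\ell_j}}$. For $d\ge2b$ to be chosen, define
\[
Q(u)_0:=0,\qquad Q(u)_j:=\nu_j^d\,p_{j-1}^2\,e_0\quad(j\ge1),\qquad F(u):=\mathcal A\big(u-Q(u)\big).
\]
The last vector of block $j-1$ and the first vector of block $j$ have the same frequency $\nu_j$. Thus $\n{DQ(u)h}_s+\n{DQ(u)^*h}_s\le4\n u_d\n h_s$. Since $Q$ does not affect the coordinates $p_j$, the inverse of $\id-Q$ is $\id+Q$, and $(I-DQ)^{-1}=I+DQ$. So $F$ is a polynomial bijection with polynomial inverse, and
\[
K^{-1}=\mathcal A^{-1}(I+DQ^*)(I+DQ)\mathcal A^{-1}.
\]
Condition $(T_{a,b})$ follows, with $\rho=1$.

\emph{Transmission through one block.} Put $R_j(\zeta):=\br{e_{\ell_j},(\zeta+V_j)^{-1}e_0}$. We claim that there are an absolute constant $C$ and points $\zeta_j\in[1,2]$ with
\begin{equation}\label{trans}
|R_j(\zeta_j)|\ge\exp(-C\ell_j).
\end{equation}
Drop the index $j$. Since $\n W\le2$, we have $V\ge c:=\exp(-2)$. So $R$ is holomorphic and bounded by $2/c$ on $\Omega:=\{\operatorname{Re}\zeta>-c/2\}$. The entries of $W$ are non-negative and $\br{e_\ell,W^\ell e_0}=1$. Hence the Taylor coefficient of $R$ of order $\ell-1$ at $0$ has modulus
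\[
\br{e_\ell,V^{-\ell}e_0}=\br{e_\ell,\exp(\ell W)e_0}\ge\ell^\ell/\ell!\ge1 .
\]
By Cauchy's estimate, $|R|\ge(c/4)^{\ell-1}$ somewhere on the circle $|\zeta|=c/4$. The two-constants theorem in $\Omega\setminus[1,2]$ bounds $|R|$ on this circle by $(2/c)^{1-\eta}\max_{[1,2]}|R|^\eta$, with an absolute $\eta\in(0,1)$. This proves \eqref{trans}.

Consequently there is $C_0=C_0(a,b)$ such that $|R_j(\zeta_j)|^2(\kappa_{j+1}/\kappa_j)^2\ge\nu_j^{-C_0}$ for all $j$. We choose $d\ge2b$ with $2d\ge C_0+1$.

\emph{The cascade.} Let $y=0$, and let $e$ be the last basis vector of block $0$. The field $\nabla f$ is a continuous polynomial on each $X_s$ with $s\ge d$. So \eqref{flow} has a unique maximal solution starting at $\eps e$. Suppose that its $X_d$-norm is bounded by some $\bar R$. Then the solution is global. With $z:=u-Q(u)$ it satisfies
\[
\dot u_j=-\kappa_j^2V_jz_j+\kappa_j^2\eta_jp_je_{\ell_j},\qquad\eta_j:=2(\kappa_{j+1}/\kappa_j)^2\nu_{j+1}^d\br{V_{j+1}z_{j+1},e_0}.
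\]
Since $\nu_{j+1}^d|z_{j+1}|\le\bar R+\bar R^2$, the functions $\eta_j(t)$ are bounded uniformly in $j$ and $t$. Define
\[
m_j:=\kappa_{j+1}^2\int_0^\infty\exp(-2\kappa_{j+1}^2t)\,p_j(t)^2\,dt .
\]
Then $m_j\le\bar R^2$ for all $j$, and $m_0>0$ because $p_0(0)=\eps\ne0$.

Fix $j\ge1$ and write $\mathcal L g:=\kappa_j^2\int_0^\infty\exp(-\zeta_j\kappa_j^2t)g(t)\,dt$. As $u_j(0)=0$, the equation gives
\[
(\zeta_j+V_j)\mathcal Lu_j=\nu_j^d\,\mathcal L(p_{j-1}^2)\,V_je_0+\mathcal L(\eta_jp_j)\,e_{\ell_j}.
\]
Apply $(\zeta_j+V_j)^{-1}$ and take the component along $e_{\ell_j}$. Using $\br{e_{\ell_j},(\zeta_j+V_j)^{-1}V_je_0}=-\zeta_jR_j(\zeta_j)$ and the Cauchy--Schwarz inequality, we find
\[
|R_j(\zeta_j)|\,\nu_j^d\,\mathcal L(p_{j-1}^2)\le C_{\bar R}\,\mathcal L|p_j|\le C_{\bar R}\,\mathcal L(p_j^2)^{1/2}.
\]
Since $1\le\zeta_j\le2$ and $\kappa_j^2\ge2\kappa_{j+1}^2$, we have $\mathcal L(p_{j-1}^2)\ge m_{j-1}$ and $\mathcal L(p_j^2)\le(\kappa_j/\kappa_{j+1})^2m_j$. By the choice of $d$, it follows that $m_j\ge C_{\bar R}^{-2}\nu_jm_{j-1}^2$. Hence
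\[
2^{-j}\log m_j\ge\log m_0+\sum_{i=1}^j2^{-i}\big(\lambda^i\log\nu_0-2\log C_{\bar R}\big).
\]
The right-hand side tends to $+\infty$ because $\lambda\ge2$. This contradicts $m_j\le\bar R^2$.
\end{proof}

\section{Applications}\label{sec:appl}

We use the standard tame calculus in Sobolev spaces on closed manifolds \cite{Ham,AG}. Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame. If $\varphi^0$ is a smooth diffeomorphism of $\T^n$, $\varphi=\varphi^0+u$ with $\n u_{H^d}$ small, and $s\ge d$ with $d$ large, then Moser's estimates read
\begin{gather*}
\n{gh}_{H^s}\lesssim\n g_{H^s}\n h_{H^d}+\n g_{H^d}\n h_{H^s},\qquad\n{h\circ\varphi^{\pm1}}_{H^s}\lesssim\n h_{H^s}+\n u_{H^s}\n h_{H^d},\\
\n{\chi\circ\varphi^{\pm1}-\chi\circ(\varphi^0)^{\pm1}}_{H^s}\lesssim_\chi\n u_{H^s}\qquad\text{for smooth }\chi .
\end{gather*}
In the three examples below, \eqref{T3} follows from tameness, and the bound on $\n{A}_{X_0\to Y_0}$ is immediate from the formula for $A$ or $A^*$. We check \eqref{T1} and \eqref{T2}.

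We write ${}^\tp$ for $L^2$-adjoints, and we equip $H^m$ with the inner product $\br{P\,\cdot,\cdot}_{L^2}$, where $P:=(1-\Delta)^m$. ``Close'' means close in $H^S$ for some large $S$. ``Rapidly'' means in every $C^k$-norm and faster than any power of time. Gradient descent is taken with a sufficiently small constant step-size.

\subsection{Isometric embeddings}
An embedding $\iota\colon\mathcal M\to\R^q$ of a closed manifold is \emph{free} if the vectors $\partial_i\iota$ and $\partial_i\partial_j\iota$, $i\le j$, are linearly independent at every point. Nash's perturbation theorem \cite{Nas} (see also \cite{Gun}) states that every smooth metric close to $g_0:=d\iota\cdot d\iota$ is induced by an embedding close to $\iota$. We use $g_0$ to define norms, $\nabla$ and $\Delta$.

\begin{corollary}
Let $\iota$ be a smooth free embedding, and let $m\ge3$ be an integer. For every smooth metric $g$ close to $g_0$, the $H^m$-gradient flow and gradient descent for $\frac12\int_{\mathcal M}|d\psi\cdot d\psi-g|^2$, started at $\psi=\iota$, converge rapidly to an isometric embedding of $(\mathcal M,g)$.
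\end{corollary}

\begin{proof}
Take $X_s=H^{m+s}$, $Y_s=H^s$, $\psi=\iota+u$ and $F(u)=d\psi\cdot d\psi-g_0$. Both $F$ and $A^\tp$ are first-order differential operators, the coefficients of $A^\tp$ involve two derivatives of $u$, and $A^*=P^{-1}A^\tp$. So \eqref{T1} holds with $b=m-1$.

With $\xi_i:=\partial_i\psi\cdot v$ we have
\[
(Av)_{ij}=(\mathcal D\xi)_{ij}-2\nabla_i\nabla_j\psi\cdot v,\qquad(\mathcal D\xi)_{ij}:=\nabla_i\xi_j+\nabla_j\xi_i .
\]
Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the span of the first and second derivatives of $\iota$. By freeness, $\mathcal I(u)v:=(d\psi\cdot v,\,-2\nabla^2\psi\cdot v,\,\Pi v)$ is a bundle isomorphism for small $u$. Put
\[
Rh:=\mathcal I^{-1}(0,h,0),\qquad B(\xi,Z):=\mathcal I^{-1}(\xi,-\mathcal D\xi,Z),\qquad\Gamma v:=(d\psi\cdot v,\Pi v).
\]
Then $AR=I$, $AB=0$ and $RA+B\Gamma=I$. The symbol of $\mathcal D$ is injective, so at $u=0$ Korn's inequality gives $\n{B(\xi,Z)}_{H^m}\gtrsim\n\xi_{H^{m+1}}+\n Z_{H^m}$. Thus Lemma~\ref{lem:ell} applies to $E:=B^\tp PB$ with weights $(m+1,m)$, and $BE^{-1}B^\tp$ has order $-2m$. By Lemma~\ref{lem:ln}, $K^{-1}$ has order $2m$. So $a=m$, and $a<2b$ because $m\ge3$. The limit is an embedding, since it is $C^1$-close to $\iota$.
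\end{proof}

\subsection{Deep residual networks}
For $\theta=(\theta_1,\dots,\theta_\ell)$ with $\theta_j\in H^m(\T^n;\R^n)$, consider the network
\[
\Phi_\theta:=(\id+\theta_\ell)\circ\dots\circ(\id+\theta_1),
\]
lifted to $\R^n$. For $m>n/2$ each layer ranges over a reproducing kernel Hilbert space. The continuous-depth version of this model is studied in \cite{BPV} for finitely many data points, by means of a local Polyak--{\L}ojasiewicz inequality. We treat a continuous data distribution.

\begin{corollary}
Let $\ell,m\ge1$ be integers, let $\mu$ be a smooth positive density on $\T^n$, and let $\theta^0$ be such that each $\id+\theta^0_j$ is a smooth diffeomorphism. Let $\Phi^\star$ be such that $\Phi^\star-\Phi_{\theta^0}$ is smooth, periodic and close to $0$. Then the $H^m$-gradient flow and gradient descent for $\frac12\int|\Phi_\theta-\Phi^\star|^2\mu$, started at $\theta^0$, converge rapidly to parameters $\theta^\infty$ with $\Phi_{\theta^\infty}=\Phi^\star$.
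\end{corollary}

\begin{proof}
Take $X_s=(H^{m+s})^\ell$, $Y_s=H^s$ and $F(u)=\mu^{1/2}(\Phi_{\theta^0+u}-\Phi_{\theta^0})$. Let $\Phi_j$ be the composition of the first $j$ layers, with $\Phi_0=\id$, and let $\Psi_j$ be the composition of the remaining ones. Then
\[
Av=\sum_jT_jv_j,\qquad T_jv_j:=\mu^{1/2}(D\Psi_j\circ\Phi_j)\,(v_j\circ\Phi_{j-1}),\qquad(A^*h)_j=P^{-1}T_j^\tp h .
\]
Moser's estimates give $\n{F(u)}_{H^s}\lesssim\n u_{H^s}$ and $\n{T_j^\tp h}_{H^s}\lesssim\n h_{H^s}+\n u_{H^{s+1}}\n h_{H^d}$. So \eqref{T1} holds with $b=m$.

Each $T_j$ is a change of variables followed by multiplication by an invertible matrix. Hence $P_j:=(T_j^\tp)^{-1}PT_j^{-1}$ is a differential operator of order $2m$, coercive on $H^m$, whose coefficients are smooth tame in $u$. We have
\[
K=\sum_jP_j^{-1}=\Sigma\,\widehat P^{-1}\Sigma^\tp,\qquad\Sigma\xi:=\sum_j\xi_j,\quad\widehat P:=\operatorname{diag}(P_j).
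\]
Apply Lemma~\ref{lem:ln} to $\Sigma$ and $\widehat P$, with $Rh=(0,\dots,0,h)$, with $B(\xi_j)_{j<\ell}=(\xi_1,\dots,\xi_{\ell-1},-\sum_{j<\ell}\xi_j)$, and with $\Gamma$ the projection onto the first $\ell-1$ components. Lemma~\ref{lem:ell} applies to $B^\tp\widehat PB$ with all weights equal to $m$. Thus $K^{-1}$ has order $2m$, and $a=b=m$.
\end{proof}

\subsection{Kernel discrepancies}
Let $\mathcal G$ be a convolution operator on $\T^n$ with real even Fourier coefficients satisfying
\begin{equation}\label{kernel}
c|k|^{-2\sigma_2}\le\widehat{\mathcal G}(k)\le C|k|^{-2\sigma_1}\quad(k\ne0),\qquad1<\sigma_1\le\sigma_2<2\sigma_1-1 .
\end{equation}
The Wasserstein gradient flow of $\mu\mapsto\frac12\br{\mu-\nu,\mathcal G(\mu-\nu)}$ is
\begin{equation}\label{mmd}
\partial_t\mu_t=\dv\big(\mu_t\nabla\mathcal G(\mu_t-\nu)\big).
\end{equation}
The case $\mathcal G=(-\Delta)^{-\sigma}$ is treated in \cite{CCCF1}. Condition \eqref{kernel} requires neither a definite order nor any regularity of $k\mapsto\widehat{\mathcal G}(k)$.

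\begin{corollary}
Assume \eqref{kernel}, and let $\mu_0$ be a smooth positive probability density. For every smooth probability density $\nu$ close to $\mu_0$, equation \eqref{mmd} has a global smooth solution starting at $\mu_0$ which converges rapidly to $\nu$. Its flow maps converge rapidly to a diffeomorphism pushing $\mu_0$ to $\nu$.
\end{corollary}

\begin{proof}
Let $X_0=L^2(\mu_0;\R^n)$, with the scale generated by $(1-\mu_0^{-1}\dv\mu_0\nabla)^{1/2}$, so that $X_s=H^s$. Let $Y_s$ be the mean-zero functions in $H^s$. Put $\varphi:=\id+u$ and
\[
\mu_u:=\varphi_\#\mu_0=(\mu_0/\det D\varphi)\circ\varphi^{-1},\qquad F(u):=\mathcal G^{1/2}(\mu_u-\mu_0),\qquad y:=\mathcal G^{1/2}(\nu-\mu_0).
\]
Then
\[
A^*h=(\nabla\mathcal G^{1/2}h)\circ\varphi,\qquad K=\mathcal G^{1/2}\mathcal E\,\mathcal G^{1/2},\qquad\mathcal E:=-\dv(\mu_u\nabla\,\cdot\,).
\]
In particular, \eqref{flow} is the equation for the flow maps of \eqref{mmd}. Moser's estimates give $\n{\mu_u-\mu_0}_{H^s}\lesssim\n u_{H^{s+1}}$, and hence \eqref{T1} with $b=\sigma_1-1$. By Lemma~\ref{lem:ell}, $\mathcal E^{-1}$ has order $-2$ on mean-zero functions. So \eqref{T2} holds with $a=\sigma_2-1$, and $a<2b$ by \eqref{kernel}.
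\end{proof}

\section{Convergence of the discrete scheme}\label{sec:discrete}

We return to the notation of \S\ref{sec:flow}. The only a priori estimate there that required $\tau=0$ was Lemma~\ref{lem:decay}.

\begin{lemma}[Discrete energy bound]\label{lem:disc}
Lemma~\ref{lem:decay} also holds for $0<\tau\le L^{-2}$, with a constant independent of $\tau$.
\end{lemma}

\begin{proof}
Let $t_0$ be a multiple of $\tau$, and let $t=t_0+\sigma\le T$ with $0\le\sigma\le\tau$. Put $x:=u_{t_0}$ and $v:=-\nabla f(x)$, so that $u_t=x+\sigma v$. By Taylor's formula,
\[
r_t=\big(I-\sigma K(x)\big)r_{t_0}+\mathcal R,\qquad\mathcal R:=\int_0^\sigma(\sigma-\sigma')D^2F(x+\sigma'v)[v,v]\,d\sigma' .
\]
Therefore
\[
w_t=H_t(x)^J\big(I-\sigma K(x)\big)r_{t_0}+H_t(x)^J\mathcal R+\int_0^\sigma D(H_t^J)(x+\sigma'v)[v]r_t\,d\sigma' .
\]
We have $v,r_t\prec_S\alpha$ by Lemma~\ref{lem:growth}$(a)$. So by Lemma~\ref{lem:quad}, the last two terms have norm $\lesssim\sigma M^2\br t^{-2}$. For $0<\kappa\le L^2$ we have $\sigma\kappa\le1$, and thus
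\[
0\le\Big(\frac1\kappa+\frac tJ\Big)^J(1-\sigma\kappa)\le\Big(\frac1\kappa+\frac{t_0}J\Big)^J\Big(1+\frac{\sigma\kappa}J\Big)^J(1-\sigma\kappa)\le\Big(\frac1\kappa+\frac{t_0}J\Big)^J .
\]
By the spectral theorem, the first term has norm at most $\n{w_{t_0}}_0$. Summing over the steps gives $\n{w_t}_0\lesssim\eps+M^2$, and we conclude as in Lemma~\ref{lem:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gd}]
Follow the affine interpolation of the iterates for as long as it stays in $U$. The proof of Theorem~\ref{thm:flow} applies to this $\tau$-curve, with Lemma~\ref{lem:disc} in place of Lemma~\ref{lem:decay}. It gives $\n{u_t}_d\le\rho/4$, so the curve never leaves $U$. All constants in that proof are independent of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
Put $r(u):=u$ and $K(u):=K_0$, and replace $\nabla f$ by $G$. Then \eqref{e1}--\eqref{e3} hold, and hence so do \eqref{crude} and Lemmas~\ref{lem:ex} and~\ref{lem:growth}. In particular $u_t\prec_S\alpha$ under \eqref{B}. The operator $H_t$ no longer depends on $u$. Instead, the evolution of $r$ contains the remainder
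\[
\mathcal Q(u):=G(u)-K_0u=\int_0^1(1-\sigma)D^2G(\sigma u)[u,u]\,d\sigma .
\]
The two rules in the proof of Lemma~\ref{lem:quad} give $\n{w_0}_0\lesssim\eps$ and $\n{H_t^J\mathcal Q(u_{t'})}_0\lesssim M^2\br t^{-2}$ for $t'\in[t-1,t]$. In continuous time and in discrete time, respectively,
\[
\dot w_t=(H_t^{-1}-K_0)w_t-H_t^J\mathcal Q(u_t),\qquad w_t=H_t^J(I-\sigma K_0)u_{t_0}-\sigma H_t^J\mathcal Q(u_{t_0}).
\]
So Lemmas~\ref{lem:decay} and~\ref{lem:disc} hold, by the same spectral inequalities. The proofs of Theorems~\ref{thm:flow} and~\ref{thm:gd} now apply unchanged.
\end{proof}

\appendix
\section{Elliptic estimates and least-norm solutions}

The first lemma is the usual tame estimate for elliptic operators (cf.\ \cite[\S II.3.3]{Ham}), in the weighted form that we need.

\begin{lemma}\label{lem:ell}
Let $E(u)$ be a symmetric matrix of differential operators on a closed manifold, with coefficients that are smooth tame in $u$. Let the $(i,j)$ entry have order at most $m_i+m_j$, for positive integer weights $m_i$. Suppose that $\br{E(0)\xi,\xi}_{L^2}\gtrsim\sum_i\n{\xi_i}_{H^{m_i}}^2$. Then, for small $u$, the operator $E(u)$ is bijective on smooth sections, and the $(i,j)$ entry of its inverse has order $-m_i-m_j$. The same holds for $-\dv(\mu_u\nabla\,\cdot\,)$ on mean-zero functions, if $\mu_u$ is smooth tame in $u$ and $\mu_0>0$.
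\end{lemma}

\begin{proof}
Put $|\xi|_n:=\sum_i\n{\xi_i}_{H^{n+m_i}}$ and $|\zeta|'_n:=\sum_i\n{\zeta_i}_{H^{n-m_i}}$. Coercivity persists for small $u$. The Lax--Milgram theorem and elliptic regularity give bijectivity, together with $|\xi|_0\lesssim|E\xi|'_0$. Apply this estimate to the derivatives of $\xi$ of order at most $n$, and bound the commutators by the Leibniz rule and interpolation. For a fixed large $d$ this yields
\[
|\xi|_n\lesssim|E\xi|'_n+|\xi|_{n-1}+\n u_{n+d}|\xi|_0 .
\]
The term $|\xi|_{n-1}$ is absorbed by interpolation between $|\xi|_n$ and $|\xi|_0$. Thus $|\xi|_n\lesssim|E\xi|'_n+(1+\n u_{n+d})|E\xi|'_0$, which is the claim for integer indices. Interpolating the linear operator $E(u)^{-1}$ between consecutive integers gives the other indices, after increasing $d$. On mean-zero functions, coercivity is the Poincar\'e inequality, and the proof is the same.
\end{proof}

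\begin{lemma}\label{lem:ln}
Let $A,R,B,\Gamma$ be differential operators with $AR=I$, $AB=0$ and $RA+B\Gamma=I$. Let $P$ be symmetric and positive, and suppose that $P$ and $E:=B^\tp PB$ are bijective on smooth sections. Then $AP^{-1}A^\tp$ is bijective, with inverse
\[
R^\tp P\big(I-BE^{-1}B^\tp P\big)R .
\]
\end{lemma}

\begin{proof}
Given $h$, put $v:=(I-BE^{-1}B^\tp P)Rh$. Then $Av=h$ and $B^\tp Pv=0$. Since $I=A^\tp R^\tp+\Gamma^\tp B^\tp$, we get $Pv=A^\tp g$ with $g:=R^\tp Pv$. Hence $AP^{-1}A^\tp g=h$. For injectivity, suppose that $AP^{-1}A^\tp g=0$. Then $A^\tp g=0$ by positivity of $P$, and so $g=R^\tp A^\tp g=0$.
\end{proof}

\end{document}
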